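\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\title{A short proof that the functor $V\mapsto\mathbb{F}_q[V]^{\otimes n}$\\ is noetherian of type $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{{\mathcal{C}}}
\newcommand{\D}{{\mathcal{D}}}
\newcommand{\F}{{\mathcal{F}}}
\newcommand{\K}{{\mathcal{K}}}
\newcommand{\Gr}{{\mathcal{G}r}}
\newcommand{\m}{{\mathfrak{m}}}
\newcommand{\Hom}{\operatorname{Hom}}

\newtheorem{thm-intro}{Theorem}
\newtheorem{conj-intro}[thm-intro]{Conjecture}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{nota}[theo]{Notation}

\begin{document}

\maketitle

\begin{abstract}
Let $P$ be the functor $V\mapsto k[V]$ on vector spaces over a finite field $k$. For $k=\mathbb{F}_2$, Djament proved that $P^{\otimes 3}\otimes F$ is noetherian, of Krull dimension at most $3$, whenever $F$ has finite length. We give a short elementary proof, which applies to $P^{\otimes n}\otimes F$ for every $n$ and every $k$. It uses no modular representation theory, no homological algebra, no Gr\"obner bases and no well-quasi-orders. Its main ingredient is a lemma of Conca and Herzog on products of ideals of linear forms, whose proof we include. The same argument establishes the strong and the extremely strong forms of the artinian conjecture.
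\end{abstract}

\noindent
\begin{small}{\em Keywords:} functor categories, generic representations, Krull filtration, grassmannians, products of linear ideals.

\noindent
{\em Mathematics Subject Classification:} 18A25 (13F20, 16P40, 16P60, 18E35).
\end{small}

\tableofcontents

\section*{Introduction}

Fix a finite field $k$, and let $\F$ be the category of functors from finite-dimensional $k$-vector spaces to $k$-vector spaces. Its objects are the {\em generic representations} of the general linear groups studied by Kuhn \cite{K1}. Those of finite length, which we call {\em finite}, are the polynomial functors with finite-dimensional values. Finitely generated functors are much harder to describe.

They are the quotients of finite sums of the standard projectives $P_U=k[\Hom(U,-)]$. Writing $P=P_k$, we have $P_U\simeq P^{\otimes\dim U}$. A functor is {\em noetherian of type $n$} if it is noetherian and lies in the $n$-th term $\K_n$ of the Krull filtration of $\F$ (see the appendix). The expected size of the standard projectives is as follows.

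\begin{conj-intro}\label{conj}
For every $n$, the functor $P^{\otimes n}$ is noetherian of type $n$.
\end{conj-intro}

Noetherianity alone is the {\em artinian conjecture} of Lannes and Schwartz; for the strong form above, see \cite[Conjecture 6.8]{K2} and \cite{P4}. Over $\mathbb{F}_2$, Powell treated $P^{\otimes 2}$ in \cite{P2}, and $P\otimes F$ for $F$ finite in \cite{P3}. Djament then treated $P^{\otimes 2}\otimes F$ in \cite{D1} and $P^{\otimes 3}\otimes F$ in \cite{D2}. The last proof rests on the generalized simplicity theorem of \cite{D1}, on derived division functors, and on computations with modular representations of linear groups.

The artinian conjecture was later proved for all $n$ by Putman and Sam \cite{PS} and by Sam and Snowden \cite{SS}; streamlined accounts are given in \cite{D3} and \cite{Kr}. These proofs do not determine the type, and Conjecture~\ref{conj} is still listed as open in \cite[\S\,1.2.2]{Gan}. We prove the following.

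\begin{thm-intro}\label{main}
For every $n\in\mathbb{N}$ and every finite functor $F$, the functor $P^{\otimes n}\otimes F$ is noetherian of type $n$.
\end{thm-intro}

The main theorem of \cite{D2}, in its sharp final form, is the case $k=\mathbb{F}_2$, $n=3$. The structure theorem that accompanies it there also follows, again for all $n$ (Corollary~\ref{structure}).

\medskip

The proof imitates a fact of linear algebra: a subspace stable under an operator is the sum of its intersections with the generalized eigenspaces. The value of $X=P^{\otimes n}\otimes F$ on a space $U$ is a direct sum of pieces indexed by the subspaces $W\subset U$ of dimension at most $n$. The piece indexed by $W$ is killed by a power of an ideal $J_W$ of the group algebra $P_U$. There are three steps.
\begin{enumerate}
\item Only finitely many subfunctors of $X$ respect this decomposition.
\item Two of our ideals need not be comaximal, but they satisfy $J_W+J_{W'}=J_{W\cap W'}$. Hence every subfunctor respects the decomposition up to an error whose generators are killed by products of ideals attached to subspaces of dimension less than $n$.
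\item Such a product contains an intersection of powers of its factors. The error is therefore built from subquotients of functors $P^{\otimes i}\otimes F'$ with $i<n$ and $F'$ finite, and induction applies.
\end{enumerate}

The decomposition is the one underlying Djament's grassmannian functor categories \cite{D1}, and the first step is the usual cross-effect argument. The closest precedents for the second are Powell's simplicity theorem \cite{P1} and its generalization in \cite{D1}. There the error is only shown to be nilpotent for Powell's endofunctor $\tilde\nabla_n$, and the work of \cite{D2} consists in understanding this condition for $n=3$. The third step is what removes this difficulty. We obtain it by taking the multilinear part of a lemma of Conca and Herzog \cite{CH}. To our knowledge, this use of their lemma is new.

\medskip

The proof of noetherianity in \cite{SS,D3,Kr} goes another way. It changes the source category to one of ordered surjections, sets up a theory of leading terms there, and proves a variant of Higman's lemma by a minimal bad sequence argument. None of these three stages is needed here. We stay in $\F$, compute with ideals of commutative rings, and obtain noetherianity and the type from the same proposition. On the other hand, the Gr\"obner method allows any finite ring at the source and any noetherian coefficients. We do not recover that generality, since we use that the two fields have the same characteristic.

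\medskip

Section~\ref{s1} introduces the ideals and the decomposition, and carries out the first step. Section~\ref{s2} contains the commutative algebra needed for the third. Section~\ref{s3} carries out the second and concludes. The appendix lists the classical facts, on quotient categories and on finite functors, that we use without proof.

\section{The grassmannian decomposition}\label{s1}

The letters $U$, $V$, $W$ denote finite-dimensional vector spaces.

\paragraph*{The ideals $J_W$.}
We regard $P_U(V)$ as the group algebra of the additive group $\Hom(U,V)$, so that $[g][h]=[g+h]$ and $1=[0]$. An {\em ideal} of $P_U$ is a subfunctor whose values are ideals. Sums, products and intersections of ideals are formed valuewise, and are again ideals.

For a subspace $W\subset U$, let $J_W$ be the kernel of the restriction $P_U\to P_W$. It is the ideal generated by the elements $[h]-1$ with $h|_W=0$. Thus $J_W^e(V)$ is spanned by the elements
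\begin{equation}\label{span}
[h]\,([h_1]-1)\cdots([h_e]-1),\qquad h,h_i\in\Hom(U,V),\quad h_i|_W=0.
\end{equation}
In particular $J_0$ is the augmentation ideal. Each $J_0(V)$ is nilpotent, because $\Hom(U,V)$ is a finite $p$-group, where $p$ is the characteristic of $k$.

A linear map vanishing on $W\cap W'$ is the sum of one vanishing on $W$ and one vanishing on $W'$. Hence
\begin{equation}\label{sum}
J_W+J_{W'}=J_{W\cap W'}.
\end{equation}
A splitting $U=W\oplus U'$ identifies $P_U$ with $P_W\otimes P_{U'}$ and $J_W$ with $P_W\otimes J_0$. Hence
\begin{equation}\label{quot}
P_U/J_W^e\simeq P^{\otimes\dim W}\otimes(P_{U'}/J_0^e),
\end{equation}
and the last factor is a finite functor (see the appendix).

Let $X$ be a functor and $a\in X(U)$. We write $\chi\mapsto\chi\cdot a$ for the morphism $P_U\to X$ given by $[h]\cdot a=X(h)(a)$. Its image is the subfunctor $\langle a\rangle$ generated by $a$. An ideal $I$ {\em kills} $a$ if it lies in the kernel of this morphism; in that case $\langle a\rangle$ is a quotient of $P_U/I$. If two ideals kill $a$, then so does every ideal contained in their sum.

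\paragraph*{Homogeneous subfunctors.}
Let $X=P^{\otimes n}\otimes F=P_{k^n}\otimes F$, with $F$ finite. By Proposition~\ref{kuhn}, the values of $X$ are finite sets, and there is an integer $e\geq 1$ such that $J_0^e$ kills $F(U)$ for every $U$.

Let $X(U,W)$ be the span of the elements $[f]\otimes y$, where $f:k^n\to U$ has image $W$ and $y\in F(U)$. For every $U$ and every linear map $h:U\to V$, we have
\begin{equation}\label{grading}
X(U)=\bigoplus_{\substack{W\subset U\\ \dim W\leq n}}X(U,W),\qquad
X(h)\big(X(U,W)\big)\subset X(V,h(W)).
\end{equation}
We write $a=\sum_W a_W$ for the decomposition of $a\in X(U)$ into {\em components}. A subfunctor of $X$ is {\em homogeneous} if it contains the components of all its elements. By (\ref{grading}), each $\langle a_W\rangle$ is homogeneous.

\begin{lm}\label{homog}
\begin{enumerate}
\item The ideal $J_W^e$ kills $X(U,W)$.
\item The functor $X$ has only finitely many homogeneous subfunctors.
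\end{enumerate}
\end{lm}

\begin{proof}
Let $\chi$ be the element (\ref{span}), and let $f$ have image $W$. Since $h_if=0$ for all $i$, we have $\chi\cdot([f]\otimes y)=[hf]\otimes(\chi\cdot y)$. This is zero because $\chi\in J_0^e(V)$.

Now let $Y$ be homogeneous, and let $a\in Y(U)\cap X(U,W)$, with $\dim W\leq n$ and $\dim U\geq n+e$. Write $U=U_0\oplus U_1\oplus\dots\oplus U_e$, where $W\subset U_0$ and $U_1,\dots,U_e$ are lines. Let $\pi_0,\dots,\pi_e$ be the corresponding projectors. By the first assertion,
$$\big([\pi_0]\,([\pi_1]-1)\cdots([\pi_e]-1)\big)\cdot a=0.$$
Expanding expresses $a$ as a combination of elements $X(\pi)(a)$, where $\pi$ is a projector onto a proper subspace of $U$. Each of these comes from the value of $Y$ on that subspace. So $Y$ is generated by the $Y(k^i)$ with $i<n+e$. These are subsets of the finite sets $X(k^i)$, which leaves finitely many possibilities for $Y$.
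\end{proof}

\section{Study of products of ideals}\label{s2}

\subsection{Ideals of linear forms}

The following lemma is due to Conca and Herzog \cite[\S\,3]{CH}, as is the idea of proving it by reduction modulo a general linear form.

\begin{lm}\label{ch}
Let $R$ be a polynomial ring in finitely many variables over a field, and let $L_1,\dots,L_r$ ($r\geq 1$) be ideals generated by linear forms. For a nonempty subset $S\subset\{1,\dots,r\}$, put $L_S=\sum_{i\in S}L_i$. Then
$$\bigcap_S L_S^{|S|}\subset L_1\cdots L_r.$$
In particular, $L_1^r\cap\dots\cap L_r^r\subset L_1\cdots L_r$.
\end{lm}

\begin{proof}
After extending scalars, we may assume that the field is infinite. We use induction on the sum of $r$ and the number of variables. There is nothing to prove if $r=1$ or if there are no variables. Let $\m$ be the ideal generated by the variables. If $\sum_iL_i\neq\m$, all the ideals are extended from a polynomial ring in fewer variables, and induction applies. So assume $\sum_iL_i=\m$, and choose a nonzero linear form $x$ lying in none of the $L_S$ that differ from $\m$.

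Let $f\in\bigcap_SL_S^{|S|}$. By induction applied to $R/(x)$, we can write $f=g+xh$ with $g\in L_1\cdots L_r$. Then $xh\in L_S^{|S|}$ for all $S$. We claim that $h\in L_S^{|S|}$ whenever $|S|<r$. If $L_S\neq\m$, this holds because, in suitable coordinates, $L_S$ is generated by variables and $x$ is another variable. If $L_S=\m$, it holds because $xh\in\m^r$ gives $h\in\m^{r-1}$.

By induction, the claim gives $h\in\prod_{j\neq i}L_j$ for every $i$. Since $x\in\sum_iL_i$, we get $xh\in L_1\cdots L_r$, and so $f\in L_1\cdots L_r$.

The last assertion follows because $L_i^r\subset L_S^{|S|}$ for $i\in S$.
\end{proof}

\subsection{Products of the ideals $J_W$}

The next statement is of Artin--Rees type. Its content is that the exponent does not depend on the space on which the functors are evaluated.

\begin{pr}\label{ar}
Let $W_1,\dots,W_r$ be subspaces of $U$, not necessarily distinct. There is an integer $N$ such that, in $P_U$,
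$$J_{W_1}^N\cap\dots\cap J_{W_r}^N\subset J_{W_1}\cdots J_{W_r}.$$
\end{pr}

\begin{proof}
Put $A=P_U(k)$ and $B_i=J_{W_i}(k)$. Choose $c\geq 1$ with $B_i^c=0$ for all $i$, and take $N=cr$.

We evaluate on $V=k^m$. The algebra $P_U(V)$ is $A^{\otimes m}$, and $J_{W_i}(V)$ is the sum of the $m$ ideals $A\otimes\dots\otimes B_i\otimes\dots\otimes A$. A nonzero product of $cr$ of these ideals involves at least $r$ different positions. Therefore:
\begin{itemize}
\item[(a)] every element of $J_{W_i}^N(V)$ is a sum of pure tensors having at least $r$ factors in $B_i$;
\item[(b)] a pure tensor having factors in $B_1,\dots,B_r$, in $r$ distinct positions, lies in $(J_{W_1}\cdots J_{W_r})(V)$.
\end{itemize}

From now on we regard $A$ only as a vector space. The polynomial ring $R=\operatorname{Sym}(A^{\oplus m})=\operatorname{Sym}(A)^{\otimes m}$ is $\mathbb{N}^m$-graded, and its part of degree $(1,\dots,1)$ is $A^{\otimes m}$. Let $L_i\subset R$ be the ideal generated by the space of linear forms $B_i^{\oplus m}$.

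Let $t\in\bigcap_iJ_{W_i}^N(V)$. By (a), $t$ lies in every $L_i^r$, hence in $L_1\cdots L_r$ by Lemma~\ref{ch}. The part of degree $(1,\dots,1)$ of this product is spanned by the pure tensors described in (b). Thus $t\in(J_{W_1}\cdots J_{W_r})(V)$.
\end{proof}

\begin{nota}
Let $\C_n$ be the smallest thick subcategory of $\F$ containing the functors $P^{\otimes i}\otimes F$ with $0\leq i\leq n$ and $F$ finite. Thus $\C_{-1}=0$.
\end{nota}

\begin{cor}\label{small}
If $W_1,\dots,W_r\subset U$ have dimension less than $n$, then $P_U/J_{W_1}\cdots J_{W_r}$ belongs to $\C_{n-1}$.
\end{cor}

\begin{proof}
For $r=0$ this functor is zero. Otherwise, by Proposition~\ref{ar}, it is a quotient of $P_U/\bigcap_iJ_{W_i}^N$. The latter embeds in $\bigoplus_iP_U/J_{W_i}^N$, which belongs to $\C_{n-1}$ by (\ref{quot}).
\end{proof}

\section{Structure of $P^{\otimes n}\otimes F$ for finite $F$}\label{s3}

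\subsection{The homogeneous hull of a subfunctor}

Let $X=P^{\otimes n}\otimes F$ and $e$ be as in Section~\ref{s1}. For a subfunctor $M$ of $X$, let $\widehat M$ be the sum of the subfunctors $\langle a_W\rangle$, where $a_W$ runs through the components of the elements of $M$. It is the smallest homogeneous subfunctor containing $M$.

\begin{pr}\label{hull}
For every subfunctor $M$ of $X$, the quotient $\widehat M/M$ belongs to $\C_{n-1}$.
\end{pr}

\begin{proof}
By Lemma~\ref{homog}, there are only finitely many distinct subfunctors $\langle a_W\rangle$. So it suffices to fix $a\in M(U)$ and $W\subset U$ of dimension at most $n$, and to show that the class $b$ of $a_W$ in $X/M$ generates an object of $\C_{n-1}$.

Let $W_1,\dots,W_s$ be the other subspaces of $U$ of dimension at most $n$. The ideal $J_W^e$ kills $b$, by Lemma~\ref{homog}. Since $a\in M(U)$, the element $b$ is also the class of $-\sum_ia_{W_i}$, so $\prod_iJ_{W_i}^e$ kills $b$ as well. By (\ref{sum}),
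$$I:=\prod_iJ_{W\cap W_i}^{2e}=\prod_i(J_W+J_{W_i})^{2e}\subset\prod_i(J_W^e+J_{W_i}^e)\subset J_W^e+\prod_iJ_{W_i}^e.$$
Hence $\langle b\rangle$ is a quotient of $P_U/I$. Two distinct subspaces of dimension at most $n$ meet in dimension less than $n$, so $P_U/I$ belongs to $\C_{n-1}$ by Corollary~\ref{small}.
\end{proof}

\subsection{The main results}

The following statement contains Theorem~\ref{main}.

\begin{theo}\label{noeth}
Every object of $\C_n$ is noetherian of type $n$.
\end{theo}

\begin{proof}
We use induction on $n$, the case $n=-1$ being trivial. Noetherian objects of type $n$ form a thick subcategory, which contains $\C_{n-1}$ by induction. It remains to treat $X=P^{\otimes n}\otimes F$ with $F$ finite.

Let $M_1\subset M_2\subset\cdots$ be subfunctors of $X$. By Lemma~\ref{homog}, the increasing sequence $(\widehat{M_i})$ is constant from some index $j$ on. For $i\geq j$, the functors $M_i/M_j$ are then subfunctors of $\widehat{M_j}/M_j$, which is noetherian by Proposition~\ref{hull} and induction. So the sequence $(M_i)$ stabilizes, and $X$ is noetherian.

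Every subobject of $X$ in $\F/\K_{n-1}$ comes from a subfunctor $M$. Since $\C_{n-1}\subset\K_{n-1}$, Proposition~\ref{hull} shows that $M$ and $\widehat M$ give the same subobject. Thus $X$ has only finitely many subobjects in $\F/\K_{n-1}$. It therefore has finite length there, and so lies in $\K_n$.
\end{proof}

The proof of Theorem~\ref{main} is complete. We add two complements, the first of which says that the type cannot be lowered.

\begin{cor}
If $F$ is finite and nonzero, then $P^{\otimes n}\otimes F$ does not belong to $\K_{n-1}$. Its Krull dimension is thus exactly $n$.
\end{cor}

\begin{proof}
This is clear for $n=0$. For $n\geq 1$, filter one factor $P$ by the powers of $J_0$. The successive quotients are $P^{\otimes(n-1)}\otimes F_i$, where $F_i=(J_0^i/J_0^{i+1})\otimes F$ is finite. Each $F_i$ is nonzero: for $V$ large, $F(V)$ and $J_0^i(V)$ are nonzero, and $J_0(V)$ is nilpotent. By induction, none of these quotients lies in $\K_{n-2}$, so $P^{\otimes n}\otimes F$ has infinite length in $\F/\K_{n-2}$. Being noetherian, it cannot lie in $\K_{n-1}$.
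\end{proof}

For the second we recall some definitions from \cite{D1,D2}. An object of $\F_\Gr$ is a functor $Z$, with values in $k$-vector spaces, on the category of pairs $(U,W)$ with $W\subset U$. A morphism $(U,W)\to(V,W')$ is a linear map $h:U\to V$ with $h(W)=W'$. The exact functor $\omega:\F_\Gr\to\F$ is given by $\omega(Z)(U)=\bigoplus_WZ(U,W)$. Subobjects of $Z$ correspond to homogeneous subfunctors of $\omega(Z)$, defined as in Section~\ref{s1}.

Let $\D_n$ be the smallest full subcategory of $\F$ with the following two properties:
\begin{itemize}
\item it contains $\omega(Z)$ whenever $Z$ has finite length and $Z(U,W)=0$ for $\dim W>n$;
\item if it contains two terms of a short exact sequence, it contains the third.
\end{itemize}
This is the category $\F^{\omega-cons(n)}$ of \cite{D2}. The {\em extremely strong artinian conjecture}, in the third form given there, asserts that it is thick for every $n$. In \cite{D2} this is proved for $k=\mathbb{F}_2$ and $n\leq 3$.

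\begin{cor}\label{structure}
For every $n$, we have $\D_n=\C_n$. In particular, $\D_n$ is thick.
\end{cor}

\begin{proof}
To prove $\D_n\subset\C_n$, it suffices to treat $\omega(Z)$ for $Z$ simple and vanishing when $\dim W>n$. Choose a nonzero element $a\in Z(U,W)$; it generates $\omega(Z)$. Choose $N$ with $J_W^N(U)=0$. An element of the form (\ref{span}) sends $a$ into $Z(V,h(W))$, so the subfunctor $J_W^N\cdot a$ is homogeneous. It vanishes on $U$, so it is zero by simplicity. Thus $\omega(Z)$ is a quotient of $P_U/J_W^N$, which lies in $\C_n$ by (\ref{quot}).

For the converse, we may assume by induction that $\C_{n-1}\subset\D_n$. Let $M$ be a subfunctor of $P^{\otimes i}\otimes F$, with $i\leq n$ and $F$ finite. By (\ref{grading}) and Lemma~\ref{homog}, $\widehat M$ is one of the functors $\omega(Z)$ that generate $\D_n$. By Proposition~\ref{hull}, $\widehat M/M$ lies in $\D_n$ too, hence so does $M$. It follows that $\D_n$ contains all subquotients of the generators of $\C_n$. Being stable under extensions, it contains $\C_n$.
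\end{proof}

\appendix

\section{Finiteness notions in the category $\F$}

\paragraph*{The Krull filtration (cf.\ \cite{Gab}).}
A full subcategory containing $0$ is {\em thick} if it is stable under subobjects, quotients and extensions. It is {\em localizing} if it is also stable under colimits. The thick subcategory generated by a class of objects consists of the finite iterated extensions of their subquotients. Noetherian objects form a thick subcategory.

Put $\K_n=0$ for $n<0$. For $n\geq 0$, let $\K_n$ be the preimage in $\F$ of the localizing subcategory of $\F/\K_{n-1}$ generated by the objects of finite length. The functor $\F\to\F/\K_{n-1}$ is exact, and every subobject of the image of a functor $X$ is the image of a subfunctor of $X$. A noetherian object of $\K_n$ has finite length in $\F/\K_{n-1}$.

\paragraph*{Finite functors.}
A functor $F$ is {\em polynomial}, in the sense of Eilenberg and Mac~Lane, if there is an integer $e\geq 1$ such that
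$$\sum_{S\subset\{1,\dots,e\}}(-1)^{|S|}\,F\Big(\sum_{i\in S}h_i\Big)=0$$
for all $U$, $V$ and all $h_1,\dots,h_e\in\Hom(U,V)$. Since $J_0^e(V)$ is spanned by the products $\prod_i([h_i]-1)$, this says that $J_0^e$ kills $F(U)$ for every $U$. Additive functors are polynomial, and so are tensor products of polynomial functors.

\begin{pr}[\cite{K1}]\label{kuhn}
The finite objects of $\F$ are exactly the polynomial functors with finite-dimensional values.
\end{pr}

In particular, finite functors are stable under tensor products. The functors $P_U/J_0^e$ are also finite. Indeed, the rule $h_1\otimes\dots\otimes h_i\mapsto\prod_j([h_j]-1)$ exhibits $J_0^i/J_0^{i+1}$ as a quotient of the $i$-th tensor power of the additive functor $k\otimes_{\mathbb{Z}}\Hom(U,-)$.

\end{document}
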